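\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\hN}{\mathfrak h_N}

\begin{document}

\title[Condensing zero-range processes]{Hydrodynamics and dynamical large deviations for condensing zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric zero-range processes with convergent jump rates and a finite critical density. We derive the hydrodynamic equation from supercritical profiles in all dimensions, and find the height of the initial piles at which it ceases to hold. In dimension one we prove the full dynamical large deviation principle, on measure-valued trajectories.
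\end{abstract}

\maketitle

\section{Introduction}

Over the last twenty-five years, the zero-range process has become the basic example of condensation in a conservative particle system. Above a critical density $\rho_c$, the invariant measures place the excess mass on very few sites \cite{ev,jmp,gss,al}, and on long time scales the condensate performs a metastable motion \cite{bl,agl}. Much less is known on the diffusive scale, where the macroscopic fluctuation theory \cite{mft} is expected to describe both the typical and the rare evolutions of the density.

In the model examined here, a site with $k$ particles sends one to each neighbor at rate $g(k)$, and $g(k)\to1$. The standard example, $g(k)=1+b/k$ with $b>2$, is not attractive. The expected hydrodynamic equation is
\begin{equation}\label{pde}
\partial_t\rho\;=\;\Delta\Phi(\rho)\;,
\end{equation}
where $\Phi$ increases from $0$ to $1$ on $[0,\rho_c]$ and equals $1$ on $[\rho_c,\infty)$. This is a one-phase Stefan problem.

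Sch\"utz and Harris \cite{sh} discussed the hydrodynamics of the condensed regime heuristically. Stamatakis \cite{st} derived \eqref{pde} for regular profiles which are everywhere subcritical. For general profiles, Loulakis and Stamatakis \cite{ls} showed that the limit points solve \eqref{pde} in a weak sense involving generalized Young measures, which does not determine the limit. To our knowledge, convergence to \eqref{pde} from a supercritical profile has remained open, even in dimension one.

The large deviations of zero-range processes were first studied in \cite{bkl}, following \cite{kov}. Matching bounds came much later, with the work of Fehrman and Gess \cite{fg}; see also \cite{fgh,gh}. These articles deal with rates for which $\Phi$ is strictly increasing, and so exclude condensation.

We first prove the hydrodynamic limit in every dimension, for any bounded profile. The initial configurations have to converge in a discrete $H_{-1}$ norm. For independent occupation variables, it suffices that the variances be $o(N^2)$ in dimension $d\ge3$ and $o(N^2/\log N)$ in dimension $2$, where $N$ is the side of the torus. Both orders are optimal: higher piles do not move at all. In dimension one no condition is needed, and the initial profile may be any finite measure.

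Our second main result is a full large deviation principle in dimension one, for the process started from a subcritical product state or from a condensed canonical state. Trajectories of finite cost may carry atoms, and the fugacity equals $1$ wherever there is condensed mass. We also show that the natural analogue of this theorem is false in dimension $d\ge2$.

\medskip
\noindent{\bf Comments on the proof}. The large deviations are obtained along the lines of Landim and Tsunoda \cite{lt}, who treated a reaction-diffusion model. Two ideas of that article are used. The first, which goes back to \cite{qrv}, is that the energy of a trajectory is bounded by its rate, and that this bound makes the nonlinear terms stable under weak convergence. The second is that the lower bound extends to all trajectories through a chain of approximations, built from convex interpolations, mollifiers and the hydrodynamic equation itself.

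Both steps have to be modified, because $\Phi$ is flat. The energy controls $\Phi(\rho)$ but not $\rho$, so the density need not converge strongly. We therefore keep the empirical jump rate as a separate variable, and identify it with $\Phi(\rho)$ by Minty's monotonicity argument \cite{mi}. The two-blocks estimate of \cite{gpv} is then needed for a single observable, for which it follows from a summation by parts. This is where dimension one enters the upper bound.

In the density argument, a convolution may destroy the finiteness of the energy, since it mixes the rough supercritical region with the subcritical one. We correct it by one implicit time step of \eqref{pde}. This step is a contraction in $H_{-1}$, a classical fact \cite{br} which here plays the part of the concavity assumption of \cite{lt}.

The hydrodynamic limit in dimension $d$ combines the same monotonicity inequality, Lemma \ref{one}, with the $H_{-1}$ method of \cite{cy,fs}. The point is that high piles, which cannot be cut off, contribute a term of the right sign.

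\smallskip
Section 2 contains the model and the statements. The hydrodynamic limit is proved in Section 3. In Section 4 we study the rate function and obtain the upper bound. Section 5 is devoted to the $I_T$-density of regular trajectories and ends with the proof of Theorem \ref{ldp}. The analytic facts used along the way are collected in Section 6.

\section{Notation and Results}

Constants denoted by $C$ do not depend on $N$, and their value may vary. We write $\lan\mu,G\ran$ for the integral of $G$ with respect to $\mu$, and identify a function with the measure of which it is the density. A time horizon $T>0$ is fixed.

\subsection{Condensing zero-range model}
Let $\T^d_N=(\mathbb Z/N\mathbb Z)^d$, $N\ge3$, and $\T^d=(\mathbb R/\mathbb Z)^d$. A configuration is a map $\eta:\T^d_N\to\{0,1,\dots\}$, and $e_x$ is the configuration with a single particle, at $x$. For a function $\zeta$ on $\T^d_N$, set $\lan\zeta\ran_N=N^{-d}\sum_x\zeta(x)$.

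The jump rate satisfies
\[
g(0)=0\;,\qquad g(k)>0\ \text{ for }k\ge1\;,\qquad \lim_{k\to\infty}g(k)=1\;.
\]
No monotonicity is assumed. Let $g^*=\sup_kg(k)$. The process $\eta_t$ has generator
\[
(L_Nf)(\eta)\;=\;N^2\sum_{x}\sum_{y\sim x}g(\eta(x))\,[f(\eta-e_x+e_y)-f(\eta)]\;,
\]
where $y\sim x$ means that the two sites are neighbors. Its law is denoted by $\PP_\eta$ or $\PP_\mu$, according to the initial condition. The empirical measure
\[
\pi^N_t\;=\;N^{-d}\sum_x\eta_t(x)\,\delta_{x/N}
\]
takes values in the space $\M$ of finite nonnegative measures on $\T^d$, with the weak topology.

For $0\le\phi<1$, let
\[
Z(\phi)=\sum_{k\ge0}\frac{\phi^k}{g(1)\cdots g(k)}\;,\qquad
\nu_\phi(k)=\frac1{Z(\phi)}\,\frac{\phi^k}{g(1)\cdots g(k)}\;,
\]
and let $R(\phi)=\phi Z'(\phi)/Z(\phi)$ be the mean of $\nu_\phi$. We assume throughout that the process is \emph{condensing}:
\[
\rho_c\;:=\;\lim_{\phi\uparrow1}R(\phi)\;<\;\infty\;.
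\]
Then $Z(1)<\infty$, the measure $\nu_1$ is well defined, and $R$ is an increasing homeomorphism from $[0,1]$ onto $[0,\rho_c]$. Set $\Phi(\rho)=R^{-1}(\rho\wedge\rho_c)$. Since $g(k+1)\nu_\phi(k+1)=\phi\,\nu_\phi(k)$,
\begin{equation}\label{mom}
\sum_kg(k)\nu_\phi(k)=\phi\;,\qquad\sum_k(k-1)g(k)\nu_\phi(k)=\phi R(\phi)\;.
\end{equation}
We fix $\alpha\in(0,1)$ and denote by $\nu$ the product measure with marginals $\nu_\alpha$. It is reversible.

\subsection{Hydrodynamic limit}
Fix a bounded measurable $\gamma:\T^d\to[0,\infty)$. A weak solution of \eqref{pde} starting from $\gamma$ is a bounded function $\rho\ge0$ such that
\[
\lan\rho_t,G\ran\;=\;\lan\gamma,G\ran+\int_0^t\lan\Phi(\rho_s),\Delta G\ran\,ds
\]
for all $t\in[0,T]$ and all smooth $G$. It is classical that such a solution exists and is unique \cite{br,bc}.

Let $(\Delta_N\zeta)(x)=N^2\sum_{y\sim x}[\zeta(y)-\zeta(x)]$. With $\tilde\zeta=\zeta-\lan\zeta\ran_N$, define
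\[
\|\zeta\|_{-1}^2\;=\;\lan\zeta\ran_N^2+\big\lan\tilde\zeta\,(-\Delta_N)^{-1}\tilde\zeta\big\ran_N\;.
\]
Denote by $\gamma^N(x)$ the average of $\gamma$ over the cube $x/N+[0,1/N)^d$, and define $\rho^N_t$ in the same way.

\begin{theorem}\label{hydro}
Let $d\ge1$, and let $\eta^N$ be configurations such that $\|\eta^N-\gamma^N\|_{-1}\to0$. Then, for every $t\in[0,T]$,
\[
\lim_{N\to\infty}\EE_{\eta^N}\big[\,\|\eta_t-\rho^N_t\|_{-1}^2\,\big]\;=\;0\;.
\]
In particular, $\pi^N_t$ converges to $\rho_t$ in probability.
\end{theorem}

The hypothesis limits the height of the initial piles. Set
\[
\hN=N\ \text{ if }d=1\;,\qquad\hN=N^2/\log N\ \text{ if }d=2\;,\qquad\hN=N^2\ \text{ if }d\ge3\;.
\]

\begin{corollary}\label{prod}
Assume that the variables $\eta_0(x)$ are independent, with means $\gamma^N(x)$ and with variances which are $o(\hN)$ uniformly in $x$. Then $\pi^N_t$ converges to $\rho_t$ in probability, for every $t\in[0,T]$.
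\end{corollary}

Take, for instance, independent variables with values in $\{0,K_N\}$ and means $\gamma^N(x)$. The corollary applies if $K_N=o(\hN)$. This order cannot be improved.

\begin{proposition}\label{frozen}
In this example, assume that $d\ge2$, $K_N/\hN\to\infty$ and $K_N/N^d\to0$. Then $\sup_{t\le T}|\lan\pi^N_t-\gamma,G\ran|\to0$ in probability, for every continuous $G$.
\end{proposition}

\subsection{Measure-valued solutions}\label{mv}
In this subsection and in the next one, $d=1$. The symbol $\iint$ stands for the Lebesgue integral over $[0,T]\times\T$.

\begin{definition}
A continuous function $\phi:\T\to[0,1]$ is the fugacity of $\mu\in\M$ if $\mu-R(\phi)$ is a nonnegative measure carried by $\{\phi=1\}$.
\end{definition}

If $\rho$ is the density of the absolutely continuous part of $\mu$, then $\phi=\Phi(\rho)$ almost everywhere. Hence a measure has at most one fugacity.

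Let $\pi$ belong to the Skorokhod space $D([0,T],\M)$. Suppose that $\pi$ is continuous, that $\pi_t$ has a fugacity $\phi_t$ for almost every $t$, and that $\nabla\phi\in L^2([0,T]\times\T)$. The energy of $\pi$ is then
\[
\Q(\pi)\;=\;\iint\frac{(\nabla\phi)^2}{\phi}\;,
\]
with $0/0=0$. In all other cases, $\Q(\pi)=\infty$.

For $H$ smooth and $\sigma$ bounded on $[0,T]\times\T$, let
\[
\ell_H(\pi,\sigma)\;=\;\lan\pi_T,H_T\ran-\lan\pi_0,H_0\ran-\int_0^T\lan\pi_t,\partial_tH_t\ran\,dt-\iint\sigma\,\Delta H\;.
\]
A pair $(\pi,E)$, where $E$ is a measurable function on $[0,T]\times\T$, is called \emph{admissible} if $\Q(\pi)<\infty$, $\iint\phi E^2<\infty$, and
\begin{equation}\label{ctrl}
\partial_t\pi\;=\;\Delta\phi-2\nabla(\phi E)\;.
\end{equation}
This equation means that $\ell_H(\pi,\phi)=2\iint\phi E\,\nabla H$ for all smooth $H$. It preserves the mass $\pi_t(\T)$.

\begin{theorem}\label{hydro1}
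Let $d=1$ and $\mu\in\M$. There is a unique trajectory $\pi$ such that $\pi_0=\mu$ and $(\pi,0)$ is admissible. If $\eta^N$ are any configurations whose empirical measures converge to $\mu$, then under $\PP_{\eta^N}$ the process $\pi^N$ converges to $\pi$ in probability in $D([0,T],\M)$.
\end{theorem}

\subsection{Dynamical large deviations}
The cost of the initial profile is
\[
S(\mu)\;=\;\sup_G\Big\{\lan\mu,G\ran-\int_\T\log\frac{Z(\alpha e^{G(u)})}{Z(\alpha)}\,du\Big\}\;,
\]
where $G$ runs over the continuous functions such that $\alpha e^G\le1$. The functional $S$ is convex, lower semicontinuous and translation invariant. By convex duality \cite{ro}, if $\mu$ has absolutely continuous part $\rho$ and singular part $\mu^{\rm s}$, then $S(\mu)=\int s(\rho)\,du+\mu^{\rm s}(\T)\log(1/\alpha)$. Here
\[
s(\rho)\;=\;\rho\log\frac{\Phi(\rho)}\alpha-\log\frac{Z(\Phi(\rho))}{Z(\alpha)}\;,\qquad s'(\rho)\;=\;\log\frac{\Phi(\rho)}\alpha\;.
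\]
The cost of an admissible pair and the rate function are
\[
\mathcal K(\pi,E)\;=\;S(\pi_0)+\iint\phi E^2\;,\qquad I_T(\pi)\;=\;\inf_E\,\mathcal K(\pi,E)\;.
\]
The infimum is over all $E$ such that $(\pi,E)$ is admissible, and $\inf\emptyset=\infty$.

\begin{theorem}\label{ldp}
Let $d=1$.

{\rm(a)} For every closed set $\mathcal C$ and every open set $\mathcal O$ of $D([0,T],\M)$,
\begin{align*}
\varlimsup_{N\to\infty}\frac1N\log\PP_\nu(\pi^N\in\mathcal C)&\;\le\;-\inf_{\mathcal C}I_T\;,\\
\varliminf_{N\to\infty}\frac1N\log\PP_\nu(\pi^N\in\mathcal O)&\;\ge\;-\inf_{\mathcal O}I_T\;.
\end{align*}
The function $I_T$ has compact level sets, and $\Q\le4I_T$.

{\rm(b)} Let $n_N/N\to M\ge\rho_c$, and start the process from its invariant measure with $n_N$ particles. The same two bounds hold, with the rate function equal to $I_T-s(M)$ on the trajectories of mass $M$ and to $\infty$ elsewhere.
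\end{theorem}

\begin{remark}
The analogue of Theorem \ref{ldp} fails for $d\ge2$, even on smooth subcritical trajectories. Let $\gamma$ be smooth and not constant, with $0<\gamma<\rho_c$. On the constant path $\pi_t=\gamma$, the $d$-dimensional version of $I_T$ equals
\[
S(\gamma)+\frac T4\int_{\T^d}\frac{|\nabla\Phi(\gamma)|^2}{\Phi(\gamma)}\,du\;,
\]
which diverges with $T$. By Proposition \ref{frozen} and \eqref{low} below, however, every neighborhood of this path has $\PP_\nu$-probability at least $e^{-CN^d}$ for $N$ large, with $C$ independent of $T$. Pathologies in dimension $d\ge2$ also occur for the KMP model \cite{he}.
\end{remark}

\begin{remark}
We do not identify the rate function for $d\ge2$. For $d=1$, we do not treat the large deviations from a deterministic initial configuration or from a subcritical canonical state.
\end{remark}

\section{Proof of Theorem \ref{hydro}}

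For a probability density $f$ with respect to $\nu$, let $E_f$ be the expectation under $f\nu$, and let $f_x(\eta)=\alpha f(\eta+e_x)$. A change of variables gives
\begin{equation}\label{ibp}
E_f\big[g(\eta(x))\,F(\eta-e_x)\big]\;=\;E_\nu[f_xF]\;.
\end{equation}
Set $D_{x,y}(f)=E_\nu[(\sqrt{f_x}-\sqrt{f_y})^2]$, and let $D(f)$ be the sum of $D_{x,y}(f)$ over all unoriented bonds. Then $E_\nu[\sqrt f\,(-L_N)\sqrt f]=N^2D(f)$. The quantity $D_{x,y}(f)^{1/2}$ satisfies the triangle inequality in $(x,y)$, and by the Schwarz inequality
\begin{equation}\label{cs}
\big|E_\nu[(f_x-f_y)F]\big|^2\;\le\;2\,D_{x,y}(f)\;E_\nu[(f_x+f_y)F^2]\;.
\end{equation}
Since $g$ is bounded, every configuration satisfies
\begin{equation}\label{low}
\nu(\eta)\;\ge\;\exp\{-CN^d(1+\lan\eta\ran_N)\}\;.
\end{equation}

The next lemma is a one-sided version of the one-block estimate. Let
\[
V(k,a,b)\;=\;(k-a)\,(g(k)-b)-g(k)\;.
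\]

\begin{lemma}\label{one}
Fix $A,M,\e>0$. There is a constant $C_\e$ with the following property. For all $N\ge C_\e$, all $a:\T^d_N\to[0,A]$ and $b:\T^d_N\to[0,1]$, and all densities $f$ supported on $\{\lan\eta\ran_N\le M\}$,
\[
E_f\big[\lan V(\eta,a,b)\ran_N\big]\;\ge\;-(A+\rho_c)\big\lan|b-\Phi(a)|\big\ran_N-\e-C_\e N^{-d}D(f)\;.
\]
\end{lemma}

\begin{proof}
If not, the inequality fails along a sequence $N\to\infty$, with constants which tend to infinity in place of $C_\e$. Since $V\ge-C(1+k)$, along this sequence $N^{-d}D(f)\to0$ and
\begin{equation}\label{contra}
E_f\big[\lan V(\eta,a,b)\ran_N\big]+(A+\rho_c)\big\lan|b-\Phi(a)|\big\ran_N\;\le\;-\e\;.
\end{equation}
Choose $n=n_N<N$ such that $n\to\infty$ and $n^2N^{-d}D(f)\to0$. Let $\mathbf v$ be a coordinate vector and let $G_x=n^{-1}\sum_{i=1}^ng(\eta(x+i\mathbf v))$. Sample $\eta$ from $f\nu$ and, independently, a uniform site $x$. The laws of $(a(x),b(x),G_x,\eta(x))$ are tight. Passing to a subsequence, they converge to the law of a vector $(\mathsf a,\mathsf b,\varphi,\xi)$.

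Fix $k\ge0$ and a bounded Lipschitz function $w$. Apply \eqref{ibp} and \eqref{cs} to the sites $x$ and $x+i\mathbf v$, with
\[
F\;=\;\mathbf 1\{\eta(x)=k\}\;w(a(x),b(x),G_x)\;,
\]
and average over $x$ and $1\le i\le n$. By the triangle inequality, the average of $D_{x,x+i\mathbf v}(f)^{1/2}$ is at most $n(N^{-d}D(f))^{1/2}$, which vanishes. Removing a particle at $x$ does not change $G_x$, and removing one at $x+i\mathbf v$ changes it by at most $g^*/n$. In the limit,
\[
g(k+1)\,E\big[w(\mathsf a,\mathsf b,\varphi)\,\mathbf 1\{\xi=k+1\}\big]\;=\;E\big[\varphi\,w(\mathsf a,\mathsf b,\varphi)\,\mathbf 1\{\xi=k\}\big]\;.
\]
The conditional law $p$ of $\xi$ given $(\mathsf a,\mathsf b,\varphi)$ thus satisfies $g(k+1)p(k+1)=\varphi\,p(k)$. Since $p$ is a probability, $\varphi\le1$ and $p=\nu_\varphi$. By \eqref{mom} and the monotonicity of $\Phi$,
\[
E[V(\xi,\mathsf a,\mathsf b)]\;=\;E\big[(R(\varphi)-\mathsf a)(\varphi-\mathsf b)\big]\;\ge\;-(A+\rho_c)\,E|\mathsf b-\Phi(\mathsf a)|\;.
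\]

It remains to account for the high piles. As $b\le1$ and $g(k)\to1$, for each $\delta>0$ the function $V(k,a,b)+\delta k$ is bounded below. By Fatou's lemma,
\[
\varliminf_N\,E_f\big[\lan V(\eta,a,b)\ran_N\big]\;\ge\;E[V(\xi,\mathsf a,\mathsf b)]-\delta M\;.
\]
For $\delta<\e/M$, the last two displays contradict \eqref{contra}.
\end{proof}

The nonzero eigenvalues of $-\Delta_N$ satisfy $\lambda_k\ge16|k|^2$, where $k$ is a nonzero integer vector with $|k_i|\le N/2$. In particular, $\|\zeta\|^2_{-1}\le\lan\zeta^2\ran_N$. Let $(\cdot,\cdot)_{-1}$ be the scalar product associated with this norm. Then
\begin{equation}\label{scal}
(\zeta,\Delta_Nv)_{-1}\;=\;-\lan\zeta v\ran_N+\lan\zeta\ran_N\lan v\ran_N\;.
\end{equation}
By translation invariance and \eqref{scal},
\begin{equation}\label{ito}
N^2\sum_{y\sim x}\|e_y-e_x\|_{-1}^2\;=\;-2\,(e_x,\Delta_Ne_x)_{-1}\;\le\;2N^{-d}\;.
\end{equation}

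\begin{proof}[Proof of Theorem \ref{hydro}]
The number of particles is conserved and $\lan\eta^N\ran_N\to\int\gamma$. We therefore deal with a finite Markov chain on which $\lan\eta\ran_N\le M$. Let $f^t$ be the density of the law of $\eta_t$ with respect to $\nu$. By \eqref{low}, the initial relative entropy is at most $CN^d$. The entropy decreases at rate at least $2N^2D(f^t)$ \cite[Appendix 1]{kl}, so that
\begin{equation}\label{diss}
\int_0^TD(f^t)\,dt\;\le\;CN^{d-2}\;.
\end{equation}

Let $\psi_\delta$ be a smooth approximation of the identity on $\T^d$, and set $a_t=\rho_t*\psi_\delta$ and $b_t=\Phi(\rho_t)*\psi_\delta$. Then $\partial_ta=\Delta b$, $0\le b\le1$ and $0\le a\le A:=\sup\rho$. All spatial derivatives of $a$ and $b$ are bounded. Evaluating these functions at the points $x/N$, we get $\partial_ta=\Delta_Nb+r$, where $\sup|r|\to0$ as $N\to\infty$.

Let $\zeta_t=\eta_t-a_t$ and $Y(t)=\EE_{\eta^N}\|\zeta_t\|_{-1}^2$. Since $L_N\eta=\Delta_Ng(\eta)$, for almost every $t$
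\[
Y'(t)=\EE_{\eta^N}\Big[2\big(\zeta_t,\Delta_N(g(\eta_t)-b_t)-r_t\big)_{-1}+N^2\sum_x\sum_{y\sim x}g(\eta_t(x))\|e_y-e_x\|_{-1}^2\Big]\;.
\]
Note that $\lan\zeta_t\ran_N\to0$ uniformly in $t$. By \eqref{scal} and \eqref{ito},
\[
Y'(t)\;\le\;-2\,\EE_{\eta^N}\big[\lan V(\eta_t,a_t,b_t)\ran_N\big]+Y(t)+o(1)\;.
\]
Apply Lemma \ref{one}, \eqref{diss} and Gronwall's lemma. Letting $N\to\infty$ and then $\e\to0$,
\[
\varlimsup_N\,Y(t)\;\le\;e^T\Big\{\|\gamma-a_0\|_{L^2}^2+2(A+\rho_c)\int_0^T\|b_s-\Phi(a_s)\|_{L^1}\,ds\Big\}\;.
\]
Moreover, $\varlimsup_N\|a_t-\rho^N_t\|_{-1}\le\|a_t-\rho_t\|_{L^2}$. Both bounds vanish as $\delta\to0$, by dominated convergence. The last assertion of the theorem follows because $|\lan\zeta G\ran_N|\le C(G)\|\zeta\|_{-1}$ for smooth $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prod}]
We have
\[
\|e_x\|_{-1}^2\;=\;N^{-2d}\Big(1+\sum_{k\ne0}\lambda_k^{-1}\Big)\;\le\;\frac{C}{N^d\,\hN}\;.
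\]
By independence, $E\|\eta_0-\gamma^N\|_{-1}^2=\sum_x{\rm Var}(\eta_0(x))\|e_x\|_{-1}^2\to0$. Hence, for some $\e_N\to0$, the event $\{\|\eta_0-\gamma^N\|_{-1}\le\e_N\}$ has probability tending to $1$. Theorem \ref{hydro} applies to every sequence of configurations taken in these events, and therefore holds uniformly on them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{frozen}]
The variance of $\lan\pi^N_0,G\ran$ is $O(K_N/N^d)$, so that $\pi^N_0\to\gamma$ in probability.

If $d\ge3$, let $r=0$ and $w=\mathbf 1_{\{0\}}$. If $d=2$, let $r=\sqrt N$ and
\[
w(x)\;=\;\Big(1-\frac{\log(|x|\vee1)}{\log r}\Big)_+\;.
\]
In both cases
\[
\sum_x|\Delta_Nw(x)|+N^2\sum_x\sum_{y\sim x}[w(y)-w(x)]^2\;\le\;C\hN\;.
\]
For $d=2$, this holds because the unscaled discrete Laplacian of $\log|x|$ is $O(|x|^{-4})$, and because each of the $O(r)$ sites adjacent to the circle $|x|=r$ contributes $O(N^2/(r\log r))$.

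With probability tending to $1$, the balls of radius $r$ around the initially occupied sites are disjoint. Indeed, for $d=2$ the expected number of pairs of such sites within distance $2r$ is $O(N^3/K_N^2)$. Fix an initial configuration with this property.

For an occupied site $z$, let $m_z(t)=\sum_xw(x-z)\eta_t(x)$, so that $m_z(0)=K_N$. Since $g$ is bounded, the drift of $m_z$ and the rate of its quadratic variation are at most $C\hN$. By Doob's inequality,
\[
\EE\,\sup_{t\le T}|m_z(t)-K_N|\;\le\;C\hN\;=\;o(K_N)\;.
\]
The ball around $z$ contains at least $m_z(t)$ particles at time $t$. Thus the configurations at times $0$ and $t$ can be matched within distance $r=o(N)$, except for at most $\sum_z(K_N-m_z(t))_+$ particles. Uniformly in $t\le T$, this number is $o(N^d)$ in probability.
\end{proof}

\section{The rate function $I_T$}\label{rate}

From now on $d=1$. In this section we show that the energy of a trajectory is controlled by its probability. We use this bound to identify the nonlinear term, and deduce the large deviations upper bound and Theorem \ref{hydro1}.

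Let $\Sigma$ be the set of measurable functions $\sigma:[0,T]\times\T\to[0,g^*]$ with the weak-$*$ topology of $L^\infty$. It is compact and metrizable. The empirical jump rate is $\sigma^N(t,u)=g(\eta_t(\lfloor Nu\rfloor))$. Let $\mathbf Q_N$ be the law of $(\pi^N,\sigma^N)$ under $\PP_\nu$, and define
\[
\I(\pi,\sigma)\;=\;\sup_U\Big\{-\varlimsup_{N\to\infty}\frac1N\log\mathbf Q_N(U)\Big\}\;,
\]
where $U$ runs over the neighborhoods of $(\pi,\sigma)$ in $D([0,T],\M)\times\Sigma$.

We estimate $\I$ through exponential moments. If $\mathcal F$ is a continuous functional and $\pi_0(\T)<M$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
\mathcal F(\pi,\sigma)\;\le\;\I(\pi,\sigma)+\varlimsup_{N\to\infty}\frac1N\log\EE_\nu\big[e^{N\mathcal F(\pi^N,\sigma^N)};\,\lan\eta_0\ran_N\le M\big]\;.
\end{equation}
By reversibility and the Feynman--Kac formula \cite[Appendix 1]{kl}, for potentials $U_t$ which are piecewise continuous in time,
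\begin{equation}\label{fk}
\log\EE_\nu\big[e^{\int_0^TU_t(\eta_t)dt};\,\lan\eta_0\ran_N\le M\big]\;\le\;\int_0^T\sup_f\big\{E_f[U_t]-N^2D(f)\big\}\,dt\;.
\end{equation}
The supremum is over the densities supported on $\{\lan\eta\ran_N\le M\}$. Finally, for smooth $G$, a Taylor expansion gives
\begin{equation}\label{ham}
e^{-N\lan\pi^N,G\ran}L_Ne^{N\lan\pi^N,G\ran}\;=\;\sum_xg(\eta(x))\,\big[\Delta G+(\nabla G)^2\big](x/N)+O(1)\;,
\end{equation}
uniformly in $\eta$.

\begin{lemma}\label{tight}
The sequence $\mathbf Q_N$ is exponentially tight. If $\I(\pi,\sigma)<\infty$, then $\pi$ is continuous and its mass is constant.
\end{lemma}

\begin{proof}
The mass is conserved, and $\nu(\lan\eta\ran_N>M)\le(\alpha^MZ(1)/Z(\alpha))^N$. Fix a smooth $G$ and $\theta,\e>0$. Apply Doob's inequality to the exponential martingales associated with $\pm\theta G$, on each interval of a partition of mesh $\delta$. By \eqref{ham},
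\[
\varlimsup_N\frac1N\log\PP_\nu\Big(\sup_{|t-t'|\le\delta}|\lan\pi^N_t-\pi^N_{t'},G\ran|>3\e\Big)\;\le\;-\theta\e+C(G)\,\delta\,(\theta+\theta^2)\;.
\]
The right-hand side tends to $-\infty$ as $\delta\to0$ and then $\theta\to\infty$. These two estimates imply exponential tightness \cite[Chapter 10]{kl}.

A trajectory with a jump, or whose mass varies, has a neighborhood of $\mathbf Q_N$-measure zero for $N$ large. This proves the second assertion.
\end{proof}

\begin{proposition}\label{energy}
If $\I(\pi,\sigma)<\infty$, then $\nabla\sigma\in L^2([0,T]\times\T)$ and
\[
\iint\frac{(\nabla\sigma)^2}\sigma\;\le\;4\,\I(\pi,\sigma)\;.
\]
\end{proposition}

\begin{proof}
For smooth $G$, let $\mathcal F=\iint\sigma(\nabla G-G^2)$. Write $g_x=g(\eta(x))$ and $G_x=G(t,(x+1)/N)$. Up to a bounded error, $N\mathcal F(\pi^N,\sigma^N)$ is the time integral of
\[
U_t\;=\;\sum_x\Big\{NG_x\,(g_x-g_{x+1})-\frac12G_x^2\,(g_x+g_{x+1})\Big\}\;.
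\]
By \eqref{ibp} and \eqref{cs} with $F=1$, we have $E_f[U_t]\le N^2D(f)$. Hence $\mathcal F\le\I$, by \eqref{cheb} and \eqref{fk}. Since $G$ is arbitrary, the claim follows from the Riesz representation theorem in $L^2(\sigma\,dt\,du)$.
\end{proof}

The following estimate compares a one-site observable with a macroscopic average, without any cutoff of large densities. For $0<\e<1$ and $n=\lfloor\e N\rfloor$, let
\[
W_\e(\eta)\;=\;\frac1N\sum_x\Big\{(\eta(x)-1)\,g(\eta(x))-\eta(x)\,\frac1n\sum_{i=1}^ng(\eta(x+i))\Big\}\;.
\]

\begin{lemma}\label{two}
If $f$ is supported on $\{\lan\eta\ran_N\le M\}$, then
\[
\big|E_f[W_\e]\big|\;\le\;2M\sqrt{g^*\e N\,D(f)}\;.
\]
\end{lemma}

\begin{proof}
By \eqref{ibp} with $F=\eta(x)$ and a summation by parts,
\[
E_f[W_\e]\;=\;\frac1{Nn}\sum_x\sum_{i=1}^nE_\nu\big[(f_x-f_{x+i})\,\eta(x)\big]\;=\;\frac1N\sum_zE_\nu\big[(f_z-f_{z+1})K_z\big]\;,
\]
where $K_z=\sum_{j=0}^{n-1}(1-j/n)\,\eta(z-j)$. Since $K_z$ is nonnegative and increasing in $\eta$, \eqref{ibp} gives $E_\nu[f_yK_z^2]\le g^*E_f[K_z^2]$ for every $y$. On the support of $f$ we have $K_z\le MN$ and $\sum_zK_z\le nMN$. Conclude with \eqref{cs} and the Schwarz inequality in $z$.
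\end{proof}

\begin{proposition}\label{ident}
If $\I(\pi,\sigma)<\infty$, then $\sigma_t$ is the fugacity of $\pi_t$ for almost every $t$.
\end{proposition}

\begin{proof}
Fix $M>\pi_0(\T)$, times $t_1<t_2$, and a continuous function $a:\T\to[0,\infty)$. Let $b=\Phi(a)$ and $\sigma^\e_t(u)=\e^{-1}\int_u^{u+\e}\sigma_t$, and consider
\[
\mathcal B_\e(\pi,\sigma)\;=\;\int_{t_1}^{t_2}\big\{\lan\pi_t,\sigma^\e_t-b\ran-\lan a,\sigma_t-b\ran\big\}\,dt\;.
\]
This functional is continuous. Indeed,
\[
\lan\pi_t,\sigma_t^\e\ran\;=\;\e^{-1}\int_\T\sigma_t(v)\,\pi_t([v-\e,v])\,dv\;,
\]
and convergence in the Skorokhod space implies bounded convergence of $\pi_t([v-\e,v])$ for almost every $(t,v)$.

Uniformly on $\{\lan\eta_0\ran_N\le M\}$,
\[
\mathcal B_\e(\pi^N,\sigma^N)\;=\;\int_{t_1}^{t_2}\big\{\lan V(\eta_t,a,b)\ran_N-W_\e(\eta_t)\big\}\,dt+o(1)\;.
\]
Fix $\theta,\e'>0$. By Lemmas \ref{one} and \ref{two}, for $N$ large and all $f$ supported on $\{\lan\eta\ran_N\le M\}$,
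\[
-\theta N\,E_f\big[\lan V(\eta,a,b)\ran_N-W_\e\big]-N^2D(f)\;\le\;N\big\{\theta\e'+2\theta^2M^2g^*\e\big\}\;.
\]
As $\e'$ is arbitrary, \eqref{cheb} and \eqref{fk} yield
\[
-\theta\,\mathcal B_\e(\pi,\sigma)\;\le\;\I(\pi,\sigma)+2\theta^2M^2g^*T\e\;.
\]

By Proposition \ref{energy}, $\sigma_t$ has a continuous version for almost every $t$, and $\sigma^\e_t$ converges to it uniformly. Letting $\e\to0$ and then $\theta\to\infty$, we obtain
\[
\int_{t_1}^{t_2}\lan\pi_t-a,\sigma_t-\Phi(a)\ran\,dt\;\ge\;0\;.
\]
The times $t_1,t_2$ are arbitrary and $C(\T)$ is separable. Hence, for almost every $t$, the integrand is nonnegative for all continuous $a\ge0$. It remains to apply Lemma \ref{minty}.
\end{proof}

\begin{corollary}\label{upper}
For all $(\pi,\sigma)$, we have $I_T(\pi)\le\I(\pi,\sigma)$ and $\Q(\pi)\le4\,\I(\pi,\sigma)$.
\end{corollary}

\begin{proof}
Assume that $\I(\pi,\sigma)<\infty$. By Lemma \ref{tight} and Propositions \ref{energy} and \ref{ident}, $\sigma$ is the fugacity $\phi$ of $\pi$ and $\Q(\pi)\le4\,\I(\pi,\sigma)$. Take $G$ as in the definition of $S$ and $H$ smooth, and let
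\[
\mathcal F\;=\;\lan\pi_0,G\ran-\int_\T\log\frac{Z(\alpha e^G)}{Z(\alpha)}\,du+\ell_H(\pi,\sigma)-\iint\sigma(\nabla H)^2\;.
\]
By \eqref{ham}, the last two terms give a mean-one exponential martingale, up to a bounded factor. Since $\nu$ is a product measure, $\EE_\nu[e^{N\mathcal F}]=e^{o(N)}$. By \eqref{cheb},
\[
S(\pi_0)+\sup_H\Big\{\ell_H(\pi,\phi)-\iint\phi(\nabla H)^2\Big\}\;\le\;\I(\pi,\sigma)\;.
\]
The Riesz theorem in $L^2(\phi\,dt\,du)$ provides a field $E$ such that \eqref{ctrl} holds and $\iint\phi E^2$ equals the supremum.
\end{proof}

We turn to the law of large numbers for perturbed dynamics. Let $E$ be a bounded measurable function on $[0,T]\times\T$, and let $E^N(t,x)$ be its average over $[x/N,(x+1)/N)$. Denote by $\PP^E_\eta$ the law of the process in which the rates of the jumps from $x$ to $x+1$ and from $x+1$ to $x$ are multiplied by $e^{E^N(t,x)/N}$ and $e^{-E^N(t,x)/N}$, respectively. We write ${\rm Ent}$ for the relative entropy. Theorem \ref{hydro1} is the case $E=0$ of the next result.

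\begin{proposition}\label{lln}
Let $E$ be bounded and $\mu\in\M$. There is a unique $\pi$ such that $\pi_0=\mu$ and $(\pi,E)$ is admissible. If the empirical measures of $\eta^N$ converge to $\mu$, then $\pi^N\to\pi$ in probability under $\PP^E_{\eta^N}$, and
\[
\lim_{N\to\infty}\frac1N\,{\rm Ent}\big(\PP^E_{\eta^N}\,|\,\PP_{\eta^N}\big)\;=\;\iint\phi E^2\;.
\]
\end{proposition}

\begin{proof}
Every $\mu\in\M$ is a limit of empirical measures, so we may fix such a sequence $\eta^N$. Multiplying a rate by $e^v$ costs $ve^v-e^v+1=v^2/2+O(|v|^3)$ times that rate. Moreover, $E^N$ and its translate by one site converge to $E$ in $L^1$. Therefore
\begin{equation}\label{ent}
\frac1N\,{\rm Ent}\big(\PP^E_{\eta^N}\,|\,\PP_{\eta^N}\big)\;=\;\EE^E_{\eta^N}\Big[\iint\sigma^NE^2\Big]+o(1)\;.
\end{equation}

Let $\mathbf Q^E_N$ be the law of $(\pi^N,\sigma^N)$ under $\PP^E_{\eta^N}$. By \eqref{ent} and \eqref{low}, ${\rm Ent}(\mathbf Q_N^E|\mathbf Q_N)\le CN$. By the entropy inequality, if $\mathbf Q_N(U)\le e^{-AN}$, then $\mathbf Q^E_N(U)\le C/A$. In view of Lemma \ref{tight}, the sequence $\mathbf Q^E_N$ is tight.

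For every $A$, a compact subset of $\{\I=\infty\}$ has an open neighborhood $U$ such that $\mathbf Q_N(U)\le e^{-AN}$ for $N$ large. Hence every limit point of $\mathbf Q^E_N$ is carried by $\{\I<\infty\}$. On this set $\Q(\pi)<\infty$ and $\sigma$ is the fugacity of $\pi$.

For smooth $H$, Dynkin's formula shows that
\[
\ell_H(\pi^N,\sigma^N)-2\iint\sigma^NE\,\nabla H
\]
is a martingale of variance $O(1/N)$, up to a uniformly vanishing error. This expression is a continuous functional of $(\pi^N,\sigma^N)$. Thus, under every limit point, $(\pi,E)$ is admissible and $\pi_0=\mu$. By Proposition \ref{uniq} there is only one such trajectory. Consequently $(\pi^N,\sigma^N)\to(\pi,\phi)$ in probability, and we may pass to the limit in \eqref{ent}.
\end{proof}

\section{$I_T$-Density}

Proposition \ref{lln} gives the lower bound for trajectories driven by a bounded field. We show in this section that these trajectories approximate all the others without loss in the cost.

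\begin{definition}
A set of admissible pairs is $I_T$-dense if, for every admissible pair $(\pi,E)$, it contains a sequence $(\pi^n,E^n)$ such that
\[
\pi^n\to\pi\ \text{ uniformly on }[0,T]\;,\qquad\varlimsup_{n\to\infty}\mathcal K(\pi^n,E^n)\;\le\;\mathcal K(\pi,E)\;,
\]
and such that $\pi^n$ has the same mass as $\pi$ whenever this mass is at least $\rho_c$.
\end{definition}

Let $\Pi$ be the set of admissible pairs $(\pi,E)$ for which $E$ is bounded and $\pi$ has a bounded density.

\begin{theorem}\label{dense}
The set $\Pi$ is $I_T$-dense.
\end{theorem}

It is convenient to work with the current $J=-\nabla\phi+2\phi E$ of an admissible pair. It satisfies
\[
\partial_t\pi+\nabla J=0\;,\qquad\iint\phi E^2=\iint\frac{(J+\nabla\phi)^2}{4\phi}\;,\qquad\iint\frac{J^2}\phi<\infty\;,
\]
the last bound because the energy is finite. In particular, $J$ is square integrable.

Let $\Pi_1$ be the set of admissible pairs whose fugacity is bounded below by a positive constant. As in \cite{lt}, we reach $\Pi_1$ by a convex interpolation. We interpolate with a profile which is not subcritical, so that the supercritical region, where the density is uncontrolled, remains supercritical.

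\begin{lemma}\label{pi1}
The set $\Pi_1$ is $I_T$-dense.
\end{lemma}

\begin{proof}
Let $(\pi,E)$ be admissible, with mass $M$, and let $\bar\rho=\max\{M,\rho_c\}$. For $0<\kappa<1$, set
\[
\pi^\kappa=(1-\kappa)\pi+\kappa\bar\rho\;,\qquad J^\kappa=(1-\kappa)J\;.
\]
The continuity equation holds, $\pi^\kappa\to\pi$ uniformly as $\kappa\to0$, and the mass is unchanged if $M\ge\rho_c$. By convexity, $\varlimsup_\kappa S(\pi_0^\kappa)\le S(\pi_0)$.

Since $\bar\rho\ge\rho_c$, the fugacity of $\pi^\kappa_t$ is $\phi_t^\kappa=\Theta_\kappa(\phi_t)$, where
\[
\Theta_\kappa(r)\;=\;\Phi\big((1-\kappa)R(r)+\kappa\bar\rho\big)\;\ge\;\max\{r,\Phi(\kappa\rho_c)\}\;.
\]
Where $\Theta_\kappa<1$, its derivative is $(1-\kappa)R'(r)/R'(\Theta_\kappa(r))$. By Lemma \ref{R}, the functions $\Theta_\kappa$ are Lipschitz uniformly in $\kappa$. Moreover, $\Theta_\kappa'\to1$ pointwise on $[0,1)$.

Almost everywhere, $\nabla\phi=0$ on $\{\phi=1\}$ and $J=\nabla\phi=0$ on $\{\phi=0\}$. Hence $(J^\kappa+\nabla\phi^\kappa)^2/\phi^\kappa$ converges almost everywhere to $(J+\nabla\phi)^2/\phi$. It is bounded by the integrable function $C(J^2+(\nabla\phi)^2)/\phi$. The lemma follows by dominated convergence, with $E^\kappa=(J^\kappa+\nabla\phi^\kappa)/(2\phi^\kappa)$.
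\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
By Lemma \ref{pi1} and a diagonal argument, it suffices to approximate a pair $(\pi,E)\in\Pi_1$ by pairs in $\Pi$ with the same mass $M$. Let $\kappa>0$ be such that $\phi\ge\kappa$, so that $\pi_t\ge R(\kappa)$ for all $t$. In this proof, $\|\cdot\|$ is the norm of $L^2([0,T]\times\T)$.

\smallskip\noindent\emph{Construction.}
By the continuity equation there is a function $h\in H^1([0,T],L^2(\T))$ such that $\nabla h=\pi-M$ and $\partial_th=-J$. Set $h_t=h_0$ for $t<0$. Let $\bar h^\e$ be the convolution of $h$ with a smooth probability density supported in $[0,\delta]\times[-\delta,\delta]$, where $\delta=\delta(\e)\le\e$ is so small that $\|\bar h^\e-h\|\le\e^2$.

The function $\bar\rho^\e=M+\nabla\bar h^\e$ is smooth and bounded below by $R(\kappa)$. It converges to $\pi$ in $\M$, uniformly in time. We have $\|\partial_t\bar h^\e\|\le\|J\|$. Since $\bar\rho^\e_0$ is an average of translates of $\pi_0$, also $S(\bar\rho^\e_0)\le S(\pi_0)$.

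For each $t$, let $\rho^\e_t$ be the solution, given by Proposition \ref{res}, of
\begin{equation}\label{step}
\rho^\e_t-\e\Delta\phi^\e_t\;=\;\bar\rho^\e_t\;,\qquad\phi^\e_t=\Phi(\rho^\e_t)\;.
\end{equation}
Set $h^\e=\bar h^\e+\e\nabla\phi^\e$, so that $\nabla h^\e=\rho^\e-M$. By the same proposition, $\rho^\e$ is bounded, $\phi^\e\ge\kappa$, and $S(\rho^\e_0)\le S(\pi_0)$. By \eqref{step}, $\Delta\phi^\e$ is bounded, hence so is $\nabla\phi^\e$.

Apply the contraction \eqref{contr} between two times. For $p=\infty$, it shows that $h^\e$ is Lipschitz in time, so that $J^\e=-\partial_th^\e$ is bounded. For $p=2$, it gives
\begin{equation}\label{Jb}
\|J^\e\|\;\le\;\|J\|\;.
\end{equation}
Thus, with $E^\e=(J^\e+\nabla\phi^\e)/(2\phi^\e)$, the pair $(\rho^\e,E^\e)$ belongs to $\Pi$ and has mass $M$. Since $0\le\phi^\e\le1$, equation \eqref{step} shows that $\rho^\e\to\pi$ in $\M$, uniformly in time.

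\smallskip\noindent\emph{Convergence of the cost.}
Let $v^\e=\nabla(\phi^\e-\phi)$. By \eqref{mono} and an integration by parts,
\[
c_0\|\phi^\e-\phi\|^2\;\le\;\int_0^T\lan\rho^\e_t-\pi_t,\phi^\e_t-\phi_t\ran\,dt\;=\;-\iint(h^\e-h)\,v^\e\;.
\]
As $h^\e-h=\e v^\e+\e\nabla\phi+(\bar h^\e-h)$, this yields
\begin{equation}\label{key}
\frac{c_0}\e\,\|\phi^\e-\phi\|^2+\|v^\e\|^2\;\le\;-\iint\nabla\phi\;v^\e+\e\|v^\e\|\;.
\end{equation}
It follows first that $v^\e$ is bounded in $L^2$, and then that $\phi^\e\to\phi$ in $L^2$. Hence $v^\e\to0$ weakly, and \eqref{key} shows that $v^\e\to0$ strongly.

In particular $h^\e\to h$ in $L^2$, so that $J^\e\to J$ in the sense of distributions. By \eqref{Jb}, this convergence is strong in $L^2$. Finally, $1/\phi^\e\le1/\kappa$ and $1/\phi^\e\to1/\phi$ in measure. Therefore
\[
\lim_{\e\to0}\iint\frac{(J^\e+\nabla\phi^\e)^2}{4\phi^\e}\;=\;\iint\frac{(J+\nabla\phi)^2}{4\phi}\;,
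\]
which completes the proof.
\end{proof}

We also need the probability of a possibly supercritical initial profile.

\begin{lemma}\label{static}
Let $\gamma\ge0$ be bounded and let $n_N/N\to\int\gamma$. There are sets $A_N$ of configurations with $n_N$ particles, whose empirical measures converge to $\gamma$ uniformly on $A_N$, such that
\[
\varliminf_{N\to\infty}\frac1N\log\nu(A_N)\;\ge\;-S(\gamma)\;.
\]
\end{lemma}

\begin{proof}
Fix an integer $K>\max\{\rho_c,\sup\gamma\}$. For $0\le a\le\rho_c$, let $p_a=\nu_{\Phi(a)}$. For $\rho_c<a\le\sup\gamma$, let
\[
p_a\;=\;(1-q)\,\nu_1+q\,\delta_K\;,\qquad q=\frac{a-\rho_c}{K-\rho_c}\;.
\]
In both cases $p_a$ has mean $a$. In the first case ${\rm Ent}(p_a|\nu_\alpha)=s(a)$. In the second,
\[
{\rm Ent}(p_a|\nu_\alpha)\;=\;s(a)+{\rm Ent}(p_a|\nu_1)\;\le\;s(a)-q\log\nu_1(K)\;.
\]
Since $g(k)\to1$, we have $\log\nu_1(K)=o(K)$, and the last term vanishes as $K\to\infty$, uniformly in $a$.

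For fixed $K$ the laws $p_a$ are uniformly integrable. Under the product of the measures $p_{\gamma^N(x)}$, the empirical measure thus converges to $\gamma$ in probability. Apply the entropy inequality and Jensen's inequality, and let $K\to\infty$. Every neighborhood of $\gamma$ has probability at least $e^{-NS(\gamma)-o(N)}$ under $\nu$. By a diagonal argument, the same bound holds for sets $A_N'$ on which the empirical measures converge uniformly to $\gamma$.

To each configuration of $A'_N$, add or remove $o(N)$ particles so as to have exactly $n_N$, and let $A_N$ be the image. Each added or removed particle changes the $\nu$-weight by a bounded factor, and each image has $e^{o(N)}$ preimages. Hence $\nu(A_N)\ge e^{-o(N)}\nu(A_N')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ldp}]
By the definition of $\I$ and a finite covering, $\mathbf Q_N$ satisfies the upper bound with rate $\I$ on compact sets. By Lemma \ref{tight} this extends to closed sets, in particular to $\mathcal C\times\Sigma$. Corollary \ref{upper} then gives the upper bound in (a).

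For the lower bound, let $(\pi,E)\in\Pi$ with $\pi\in\mathcal O$, and let $n_N/N\to\pi_0(\T)$. Take the sets $A_N$ of Lemma \ref{static} for $\gamma=\pi_0$, and let $\eta^N\in A_N$ minimize $\PP_\eta(\pi^N\in\mathcal O)$. The entropy inequality gives
\[
\log\PP_{\eta^N}(\pi^N\in\mathcal O)\;\ge\;-\,\frac{{\rm Ent}(\PP^E_{\eta^N}|\PP_{\eta^N})+\log2}{\PP^E_{\eta^N}(\pi^N\in\mathcal O)}\;.
\]
By Proposition \ref{lln} and Lemma \ref{static},
\begin{equation}\label{lb}
\varliminf_{N\to\infty}\frac1N\log\PP_\nu\Big(\pi^N\in\mathcal O\,,\ \sum_x\eta_0(x)=n_N\Big)\;\ge\;-\mathcal K(\pi,E)\;.
\end{equation}
Since $\mathcal O$ is open, Theorem \ref{dense} yields the lower bound in (a).

To obtain the regularity of $I_T$, let
\[
\I_0(\pi)\;=\;\sup_{\mathcal O\ni\pi}\Big\{-\varlimsup_N\frac1N\log\PP_\nu(\pi^N\in\mathcal O)\Big\}\;,
\]
where $\mathcal O$ is open. This function is lower semicontinuous. As $\Sigma$ is compact, $\I_0(\pi)=\inf_\sigma\I(\pi,\sigma)$. Corollary \ref{upper} gives $I_T\le\I_0$ and $\Q\le4\I_0$, while the lower bound gives $\I_0\le I_T$. Hence $I_T=\I_0$. By the lower bound, each level set of $I_T$ is contained in one of the compact sets provided by Lemma \ref{tight}. This proves (a).

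The initial law in (b) is $\nu$ conditioned on $\sum_x\eta(x)=n_N$. By Chebyshev's inequality, this event has probability at most $\alpha^{n_N}(Z(1)/Z(\alpha))^N$. Since $M\ge\rho_c$, this bound equals $e^{-Ns(M)+o(N)}$. Lemma \ref{static}, with $\gamma\equiv M$, gives the matching lower bound.

The lower bound in (b) now follows from \eqref{lb} and Theorem \ref{dense}, since the approximations preserve the mass $M$. For the upper bound, apply (a) to $\mathcal C\cap\{|\pi_0(\T)-M|\le\e\}$ and let $\e\to0$, using the compactness of the level sets.
\end{proof}

\section{Appendix}

We gather here the properties of $R$ and of the equation \eqref{ctrl} used above.

\begin{lemma}\label{R}
There are constants $c_0>0$ and $C<\infty$ such that $c_0\le R'(r)\le CR'(r')$ for all $0\le r\le r'<1$.
\end{lemma}

\begin{proof}
The variance of $\nu_r$ equals $rR'(r)$, and it is at least $\nu_r(0)\nu_r(1)$. Hence $R'\ge c_0:=1/(g(1)Z(1)^2)$. On $[0,1/2]$ the function $R'$ is bounded, so the second inequality is clear there. The second moment $m_2(r)$ of $\nu_r$ increases with $r$. Thus, for $r\ge1/2$,
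\[
R'(r)\;\le\;2m_2(r')\;\le\;2R'(r')+2\rho_c^2\;\le\;CR'(r')\;.\qedhere
\]
\end{proof}

Let $\mu=R(\phi)+m$ and $\mu'=R(\phi')+m'$ be two measures on $\T$ with fugacities $\phi$ and $\phi'$. Then $\lan m-m',\phi-\phi'\ran=\lan m,1-\phi'\ran+\lan m',1-\phi\ran\ge0$, so that
\begin{equation}\label{mono}
\lan\mu-\mu',\phi-\phi'\ran\;\ge\;c_0\int_\T(\phi-\phi')^2\,du\;.
\end{equation}
The next lemma is a converse.

\begin{lemma}\label{minty}
Let $\mu\in\M$, and let $\sigma\ge0$ be continuous on $\T$. If $\lan\mu-a,\sigma-\Phi(a)\ran\ge0$ for all continuous $a\ge0$, then $\sigma$ is the fugacity of $\mu$.
\end{lemma}

\begin{proof}
Taking $a=\rho_c+\theta(\sigma-1)_+$ and letting $\theta\to\infty$, we get $\sigma\le1$. Let $m=\mu-R(\sigma)$, and let $\psi:\T\to[0,1]$ be continuous. Take $a=R(\sigma+\theta(\psi-\sigma))$, divide by $\theta$ and let $\theta\downarrow0$. This gives $\lan m,\sigma-\psi\ran\ge0$.

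Choose $\psi=\sigma-\chi\sigma$ and then $\psi=\sigma+\chi(1-\sigma)$, where $\chi:\T\to[0,1]$ is an arbitrary continuous function. We find that $m\ge0$ on $\{\sigma>0\}$ and $m\le0$ on $\{\sigma<1\}$. On $\{\sigma=0\}$ we have $m=\mu\ge0$. Hence $m$ is nonnegative and carried by $\{\sigma=1\}$.
\end{proof}

\begin{proposition}\label{uniq}
Let $E$ be bounded. If $(\pi,E)$ and $(\pi',E)$ are admissible and $\pi_0=\pi'_0$, then $\pi=\pi'$.
\end{proposition}

\begin{proof}
Let $w_t$ be the mean-zero primitive of $\pi_t-\pi'_t$, and let $\psi=\phi-\phi'$ be the difference of the fugacities. Up to a function of time only, $\partial_tw=\nabla\psi-2\psi E$, which is square integrable. By \eqref{mono},
\[
\frac12\frac d{dt}\int_\T w_t^2\;=\;-\lan\pi_t-\pi_t',\psi_t\ran-2\int_\T w_t\psi_tE_t\;\le\;\frac{\sup|E|^2}{c_0}\int_\T w_t^2\;.
\]
Gronwall's lemma gives $w=0$.
\end{proof}

The last result concerns the implicit time step of \eqref{pde}. It is classical \cite{br}, and we include the short proof.

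\begin{proposition}\label{res}
Let $\e>0$, and let $f>0$ be continuous on $\T$. There is a unique bounded function $\rho\ge0$ such that $\phi=\Phi(\rho)\in W^{2,\infty}(\T)$ and $\rho-\e\Delta\phi=f$. It satisfies
\[
\min f\le\rho\le\max f\;,\qquad S(\rho)\le S(f)\;.
\]
Moreover, let $f_i=M+\nabla h_i$, $i=1,2$, be two such data, with $h_i$ periodic, and let $\phi_i$ be the fugacities of the solutions. Then, for $2\le p\le\infty$,
\begin{equation}\label{contr}
\big\|(h_1+\e\nabla\phi_1)-(h_2+\e\nabla\phi_2)\big\|_{L^p}\;\le\;\|h_1-h_2\|_{L^p}\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi_j(r)=\Phi(r_+)+r/j$, a bi-Lipschitz map of $\mathbb R$, and let $B_j$ be a primitive of $\Phi_j^{-1}$. The minimizer $\phi^j$ of $\int\{(\e/2)(\nabla\phi)^2+B_j(\phi)-f\phi\}$ over $H^1(\T)$ is of class $C^2$. The function $\rho^j=\Phi_j^{-1}(\phi^j)$ solves $\rho^j-\e\Delta\phi^j=f$. Evaluating this equation at the extrema of $\phi^j$ gives $\min f\le\rho^j\le\max f$.

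Thus $\phi^j$ is bounded in $W^{2,\infty}$. Along a subsequence, $\phi^j\to\phi$ uniformly and $\rho^j\to\rho$ weakly-$*$. The inequality $\lan\rho^j-a,\phi^j-\Phi_j(a)\ran\ge0$ passes to the limit, and Lemma \ref{minty} gives $\phi=\Phi(\rho)$. This proves existence and the bounds on $\rho$. By the convexity of $s$,
\[
S(f)-S(\rho)\;\ge\;\int_\T s'(\rho)(f-\rho)\;=\;\e\int_\T\frac{(\nabla\phi)^2}\phi\;\ge\;0\;.
\]

Let $w$ be the function on the left-hand side of \eqref{contr}, so that $\nabla w=\rho_1-\rho_2$. For $p<\infty$,
\[
\int_\T|w|^{p-2}w\;\nabla(\phi_1-\phi_2)\;=\;-(p-1)\int_\T|w|^{p-2}(\rho_1-\rho_2)(\phi_1-\phi_2)\;\le\;0\;.
\]
Hence $\int|w|^p\le\int|w|^{p-1}|h_1-h_2|$, and \eqref{contr} follows from H\"older's inequality. The case $p=\infty$ is obtained in the limit. Taking $h_1=h_2$ gives uniqueness.
\end{proof}

\end{document}
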